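\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\af}{\mathfrak a}
\newcommand{\ab}{\mathbf a}
\newcommand{\mf}{\mathfrak m}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Ns}{\mathsf N}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[NLS at the probabilistic critical regularity]{Nonlinear Schr\"odinger equations with random data at the probabilistic critical regularity}
\author{Claude}
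\date{Autonomous unpublished manuscript}

\begin{abstract}
Deng, Nahmod and Yue proved that the Wick-ordered Schr\"odinger equation of odd degree $p$ on $\T^d$ is almost surely locally well-posed for Gaussian data of any regularity above $s_{pr}=-1/(p-1)$. We reach the critical space $H^{s_{pr}}$ itself, for every $d\ge2$ and every odd $p\ge3$. The margin required of the data is a fixed power of a logarithm instead of a power of the frequency. The solution is the sum of its full Picard series, which converges absolutely almost surely.

The proof compares each iterate with white noise through the operator norm of its derivative with respect to the data. The endpoint with no logarithmic factor remains open.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Gaussian initial data for a nonlinear Schr\"odinger equation can be far rougher than the deterministic theory permits. For a nonlinearity of degree $p$ on the torus, Deng, Nahmod and Yue \cite{DNY1} predicted the threshold $s_{pr}=-1/(p-1)$, and in \cite{DNY2} they proved almost sure local well-posedness at every regularity $s>s_{pr}$. Their construction uses finitely many iterations, each of which gains a power of the frequency. As $s\downarrow s_{pr}$ the gain vanishes and the number of iterations becomes infinite.

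In this paper we solve the equation at the regularity $s_{pr}$ by controlling all the iterations. Section \ref{setup} states the result, Section \ref{scaling} explains why a logarithm appears, and Section \ref{earlier} discusses earlier work.

\subsection{Setup and main result}\label{setup}
Fix $d\ge2$ and an odd $p\ge3$, and let $\T^d=(\mathbb R/2\pi\Z)^d$. Put
\[
\nu=\frac1{p-1}=-s_{pr},\qquad \alpha=\frac d2-\nu,\qquad \ell(x)=\log(e+|x|).
\]
With $g_k$ independent standard complex Gaussians, we consider the data
\begin{equation}\label{data}
f=\sum_{k\in\Z^d}\rho_kg_ke^{ik\cdot x},\qquad 0\le\rho_k\le C_f\jb k^{-\alpha}\ell(k)^{-\kappa},
\end{equation}
where $\rho_k$ is deterministic and $C_f$ is arbitrary. For dyadic $N\ge1$ let $\Pi_N$ be the projection to $\jb k\le N$. Let $\Delta_N=\Pi_N-\Pi_{N/2}$ and $\sigma_N=\sum_{\jb k\le N}\rho_k^2$. Define the Wick polynomials by
\begin{equation}\label{wick}
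\sum_{a,b\ge0}\frac{x^ay^b}{a!\,b!}W^{a,b}(z;\sigma)=e^{xz+y\bar z-\sigma xy},\qquad W_N^{2h}=W^{h,h}(\cdot\,;\sigma_N),\quad W_N^{2h+1}=W^{h+1,h}(\cdot\,;\sigma_N).
\end{equation}
As in \cite{DNY2}, the equation is understood through the truncated systems
\begin{equation}\label{nls}
(i\partial_t+\Delta)u_N=\Pi_NW_N^p(u_N),\qquad u_N(0)=\Pi_Nf,
\end{equation}
whose solutions are global by conservation of mass.

\begin{thm}\label{main}
Let $d\ge2$, let $p\ge3$ be odd, and assume \eqref{data} with $\kappa=d+p+12$. Almost surely there is $\tau>0$ such that the following hold on $[-\tau,\tau]$.
\begin{enumerate}
\item The sequence $u_N$ converges in $C_t^0H_x^{s_{pr}}$ to a limit $u$ with $u(0)=f$. In particular $\Pi_NW_N^p(u_N)$ converges in distributions to $(i\partial_t+\Delta)u$.
\item We have $u=e^{-iB(t)}e^{it\Delta}v$, where $B$ is real and continuous and $v$ is the sum of the full Picard series \eqref{series}. This series converges absolutely in $C_t^0H_x^{s_{pr}}$.
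\item The function $\widetilde u=e^{it\Delta}v$ solves the gauged equation \eqref{limiteq} in distributions, each nonlinear term being the limit of its values on $\Pi_N\widetilde u$.
\end{enumerate}
\end{thm}

\begin{rem}
With equality in \eqref{data}, $f$ almost surely belongs to $H^{s_{pr}}$ and to no $H^s$ with $s>s_{pr}$. Such data are not covered by \cite{DNY2}. When $d=p=3$ they are the Gaussian free field with its coefficients divided by $\ell(k)^{18}$. The proof does not use the sign of the nonlinearity.
\end{rem}

\begin{rem}\label{subcrit}
If $\rho_k\lesssim\jb k^{-s-d/2}$ with $s>s_{pr}$, then $u_N$ and the series converge in $C_t^0H_x^{s'}$ for all $s'<s$; see Section \ref{proofmain}. For $d\ge2$ this recovers the convergence in \cite[Theorem 1.1]{DNY2}, and replaces the finite expansion with remainder given there by a convergent series.
\end{rem}

\begin{rem}\label{limits}
Some logarithm is necessary for a theorem in $H^{s_{pr}}$: with equality in \eqref{data} and $\kappa\le1/2$, the data are not in that space. We do not claim that our $\kappa$ is optimal, and we do not decide whether $u_N$ converges in $C_t^0H_x^{s_{pr}-}$ when $\kappa=0$. Unlike \cite{DNY2}, we do not treat $d=1$ or give a tail bound for $\tau$. We also make no assertion about $W_N^p(\Pi_Nu)$, the mass of $\Pi_Nu$ not being conserved.
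\end{rem}

\subsection{The critical scaling}\label{scaling}
The following heuristic is not used in the proof. A mode of size $N$ takes part in about $N^{(p-1)d-2}$ resonant interactions with modes of the same size. With square root cancellation, their effect on it in unit time has relative size
\[
N^{((p-1)d-2)/2}\big(N^{-\alpha}\ell(N)^{-\kappa}\big)^{p-1}=\ell(N)^{-(p-1)\kappa}.
\]
In the second iterate each dyadic shell also acts back on the low modes, with strength $\ell(N)^{-2(p-1)\kappa}$. Thus all scales interact, and about $\log N/\log\log N$ iterations are needed to gain one power of $N$. When $\kappa=0$ the action on the low modes is not summable, and one expects either divergence or a further renormalization.

\subsection{Earlier works}\label{earlier}
Bourgain \cite{Bou} treated the cubic equation on $\T^2$ with Gibbs data. Higher powers were treated in \cite{DNY1}, and the whole subcritical range in \cite{DNY2}; see \cite{OT} for a recent discussion. Later work concerns non-algebraic nonlinearities near the deterministic threshold \cite{Luo} and radial data on the ball \cite{BCST}. For the integrable case $(d,p)=(1,3)$, the preprint \cite{Deya} treats white noise, which is exactly critical, by spectral methods. We know of no earlier result at the regularity $s_{pr}$ on $\T^d$ with $d\ge2$.

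From \cite{DNY2} we take the gauge transform, the cancellation of pairings, the counting of frequencies through nested partial sums, and the idea of conditioning on low modes. The reduction to finitely many random matrices in Proposition \ref{diagram} is a version of an argument in \cite{DH1,DNY2}. The noncommutative Khintchine inequality has been applied to random tensors (see \cite{Kan} and the references there) and to Dyson series \cite{BDH}. Our repeated use of Pisier's inequality \cite{Pis} is in the spirit of Adamczak and Wolff \cite{AW}. Picard series were summed for deterministic data by Christ \cite{Chr}, and were controlled to logarithmic order for single-scale random data by Deng and Hani \cite{DH2}.

\section{Overview of the proof}

\subsection{Comparison with white noise}
Suppose that an iterate, as a function of the Gaussians in one dyadic shell, has a derivative of small operator norm. Pisier's inequality then allows us to replace it, inside any seminorm, by a small multiple of an independent white noise. Momentum conservation restricts the frequencies involved. After doing this for $p-1$ inputs of the nonlinearity, we are left with an explicit Gaussian random operator, which is estimated once. The derivative of an iterate is a sum of products of operators of the original kind, so the estimates close. We never expand an iterate into Wiener chaoses.

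\subsection{Freezing the low modes}
For iterates of degree $n$, each replacement loses a power of $n$. The logarithm in \eqref{data} pays for this at frequencies above $R\approx2^{\sqrt n}$. We therefore condition on the modes below $R$ and double $n$ at each stage. Conditional expectations of degree at most $n$ are inherited from the previous stage. Those of higher degree are bounded with a loss $R^C=e^{C\sqrt n}$, which is absorbed by slightly decreasing the radius of convergence, as in a Newton scheme.

\subsection{Outline of the paper}
Sections \ref{defs} and \ref{ests} contain the definitions and the explicit Gaussian estimate. Section \ref{ansatz} introduces the series and states the a priori estimates, Proposition \ref{apriori}. This is proved in Sections \ref{compare} and \ref{proofprop}, and Theorem \ref{main} is deduced in Section \ref{proofmain}.

\section{Preliminaries I: Definitions}\label{defs}

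\subsection{Parameters and notation}
The letters $N,M,K$ denote dyadic numbers $\ge1$. Constants depend only on $d,p,C_f$ unless otherwise stated, and are uniform in $\tau\in(0,1]$. Put
\begin{equation}\label{params}
A=p+4,\qquad\beta(K)=K^{-\alpha}\ell(K)^{-A-2},\qquad\gamma_M=M^{-\alpha}\ell(M)^{2-\kappa}.
\end{equation}
We will use $\nu\le\alpha<d/2$ and $\ell(xy)\le2\ell(x)\ell(y)$. The \emph{shell} $M$ is $\{k:M/2<\jb k\le M\}$. We write $\E_M$ for conditional expectation given $\{g_k:\jb k\le M\}$, so that $\E_{1/2}=\E$. Finally $z^+=z$ and $z^-=\bar z$.

\subsection{Multilinear operators}
In a list of frequencies with signs, a \emph{pairing} consists of two entries with equal frequencies and opposite signs. It is \emph{over-paired} if a third entry has the same frequency. For such a list let $c=\sum_{\mathcal P}(-1)^{|\mathcal P|}$, summed over all collections $\mathcal P$ of disjoint pairings. If some pairing is not over-paired, inserting it into or removing it from $\mathcal P$ shows that $c=0$.

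For odd $3\le q\le p$, give $k_i$ the sign $\zeta_i=(-1)^{i+1}$, $0\le i\le q$, and set
\[
c_q=c(k_0,\dots,k_q),\qquad c_q'=\mathbf 1_{k_0=k_1=0}\,c(k_2,\dots,k_q).
\]
These coefficients are bounded, and on their supports
\begin{equation}\label{simple}
\text{every pairing is over-paired or has frequency }0.
\end{equation}

We work with $2\pi$-periodic functions of time. Let $\omega(\mu)=\jb\mu^{1/2}\ell(\mu)^2$. For $a=(a_k(t))_{k\in\Z^d}$ define
\[
\|a\|_X^2=\sum_{k}\sum_{\mu\in\Z}\omega(\mu)^2|\widehat{a_k}(\mu)|^2,\qquad\|a\|_Z^2=\sum_k\jb k^{-2\nu}\|a_k\|_{L^\infty}^2.
\]
We regard $X$ as a real Hilbert space. Since $\sum\omega^{-2}<\infty$, we have $\sum_\mu\|\widehat a(\mu)\|_{\ell^2}\lesssim\|a\|_X$.

Define $\mathcal I$ by $\mathcal Ie^{i\mu t}=(e^{i\mu t}-1)/(i\mu)$ for $\mu\ne0$, and let $\mathcal I1$ be a fixed smooth periodic function equal to $t$ on $[-1,1]$. Then $\mathcal Ia=\int_0^ta$ on $[-1,1]$, and by Cauchy--Schwarz
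\begin{equation}\label{duhamel}
\|\mathcal Ia\|_X^2\lesssim\sum_{k,\mu}\varpi(\mu)|\widehat{a_k}(\mu)|^2,\qquad\varpi(\mu)=\jb\mu^{-1}\ell(\mu)^4.
\end{equation}
Let $\eta_\tau$ be the periodization of $\eta(t/\tau)$, where $\eta$ is smooth, equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Then $\|\widehat{\eta_\tau}\|_{\ell^1}\lesssim1$. For $c\in\{c_q,c_q'\}$ put
\begin{equation}\label{defM}
\Mc_c(a_1,\dots,a_q)_{k_0}=-i\,\mathcal I\Big[\eta_\tau\sum_{\zeta_0k_0+\dots+\zeta_qk_q=0}c\,e^{it\Omega}\prod_{i=1}^q(a_i)_{k_i}^{\zeta_i}\Big],\qquad\Omega=-\sum_{i=0}^q\zeta_i|k_i|^2 .
\end{equation}

\subsection{Tensors and working norms}
A \emph{$j$-tensor} is a finitely supported array of continuous functions of time, indexed by $j$ frequencies $k_i$ and $j$ signs $\zeta_i$. The tensor $a_1\otimes\dots\otimes a_j$ has entries $\prod(a_i)_{k_i}^{\zeta_i}$. An entry has \emph{momentum} $\sum\zeta_ik_i$ and \emph{charge} $\sum\zeta_i$. Let $P_K$ keep the entries with momentum of size at most $K$, and let $P_*$ keep those with zero momentum and zero charge.

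Let $j=q-1$. Choose $c\in\{c_q,c_q'\}$, choose one of the $q$ arguments of $\Mc_c$ as the \emph{input}, and choose an ordering of the others. Substituting a $j$-tensor $T$ for the product of those others in \eqref{defM} gives a real-linear operator $L[T]$ acting on the input. Define
\begin{equation}\label{opnorm}
|T|=\sum_{\text{choices}}\ \sup_{N,N'}\,\jb{\log(N/N')}^2\|\Delta_NL[T]\Delta_{N'}\|_{X\to X}.
\end{equation}
For $j=1$ let $|T|$ be the sum of the $Z$ norms of its two components. For the other values of $j$ let $|T|=0$. Since $\varpi\in\ell^3$, \eqref{duhamel} and the H\"older and Hausdorff--Young inequalities give
\begin{equation}\label{short}
|T|\le C_{\operatorname{supp}T}\,\tau^{2/3}\max\|\text{entries of }T\|_{L^\infty}\qquad(j\ge2).
\end{equation}

\emph{White noise} on $X$ is $\xi_k(t)=\sum_\mu\omega(\mu)^{-1}g_{k,\mu}e^{i\mu t}$, with new independent standard complex Gaussians $g_{k,\mu}$. For a seminorm $\Ns$, the quantity $\E_\xi\Ns(\xi)$ means the increasing limit over finite truncations of $\xi$. By downward induction on $j$, starting with $\|T\|=0$ for $j=p$, define
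\begin{equation}\label{bignorm}
\|T\|=|T|+\sum_K\beta(K)\,\E_\xi\|P_K(\xi\otimes T)\|,\qquad0\le j\le p-1 .
\end{equation}
These seminorms are invariant under permutations of the indices. They are increasing limits of continuous seminorms, obtained by truncating $\xi$ and the sums over $K$. Inequalities for continuous seminorms therefore apply to them by monotone convergence.

\begin{df}[Diagrams]
Starting from the scalar $1$, apply steps of two kinds.
\begin{itemize}
\item A \emph{Gaussian step} is $T\mapsto P_K(\xi\otimes T)$, with a new copy of $\xi$. We call $K$ its \emph{radius}.
\item An \emph{end step} is $T\mapsto P_*(b\otimes T)$, with $\|b\|_X\le1$. A dyadic number $M$ is attached to it.
\end{itemize}
A \emph{block} is a nonempty run of Gaussian steps followed by one end step, whose $M$ is at most every radius in the run. A \emph{diagram} is the result of applying some blocks (possibly none), and then a run of Gaussian steps (possibly empty) called the \emph{outer chain}.
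\end{df}

In a nonzero diagram each block has zero momentum and zero charge. In particular it has an odd number of Gaussian steps.

\section{Preliminaries II: Estimates}\label{ests}

\subsection{Gaussian inequalities}
\begin{lem}\label{gauss}
Let $g,g'$ be independent standard Gaussian vectors in $\mathbb C^n$, let $1\le\theta<\infty$, and let $\Ns$ be a continuous seminorm on a real normed space.
\begin{enumerate}
\item If $F$ is a polynomial in $(g,\bar g)$ with values in that space, then
\[\|\Ns(F(g)-\E F)\|_{L^\theta}\le\tfrac\pi2\|\Ns(DF(g)g')\|_{L^\theta}.\]
\item If the space is $X$ and $D:\mathbb C^n\to X$ is real-linear, then $\|\Ns(Dg)\|_{L^\theta}\lesssim\sqrt\theta\,\|D\|\,\E_\xi\Ns(\xi)$. In particular $\Ns(a)\lesssim\|a\|_X\E_\xi\Ns(\xi)$.
\item Let $\mathsf A_{xy}=\sum h_{xyi_1\dots i_l}\,g^{(1)}_{i_1}\cdots g^{(l)}_{i_l}$, where the $g^{(i)}$ are independent standard Gaussian vectors and each index takes at most $n$ values. Then
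\[\big\|\|\mathsf A\|_{\mathrm{op}}\big\|_{L^\theta}\le C_l(\theta+\log n)^{l/2}\max\|h\|_{\mathrm{op}}.\]
The maximum is over all \emph{flattenings}, that is, all ways of viewing $h$ as a matrix with $x$ among the row indices and $y$ among the column indices.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is Pisier's inequality \cite[Theorem 2.2]{Pis}. Part (3) is the noncommutative Khintchine inequality applied $l$ times; see \cite{HP,BLNH,Kan}. In (2), the equivalence of Gaussian moments \cite[Chapter 3]{LT} reduces us to $\theta=1$. By continuity we may assume that the range of $D$ lies in the span of a finite truncation of $\xi$. Comparing covariances, this truncation of $\|D\|\xi$ has the law of $Dg$ plus an independent centered Gaussian. Jensen's inequality concludes.
\end{proof}

\subsection{Lattice point counting bounds}
The next lemma is a version of \cite[Lemma 4.5]{DNY2} in which the loss is only logarithmic. Balls may have any center.

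\begin{lem}\label{count}
Consider two or three vectors $x_i=\zeta_ik_i\in\Z^d$ without a pairing, with $\sum x_i$ and $\sum\zeta_i|x_i|^2$ prescribed.
\begin{enumerate}
\item If there are two, and one lies in a ball of radius $K$, there are $O(K^{d-1})$ possibilities.
\item If there are three, and two lie in balls of radii $K$ and $K'$, there are $O((KK')^{d-1}\ell(KK'))$ possibilities.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), $x_1$ lies on a sphere or, as there is no pairing, on a hyperplane. For (2) we first show that, for any ball $\mathbb B$ of radius $O(K)$,
\begin{equation}\label{orth}
\#\{(x,y):|x|\lesssim K,\ y\in\mathbb B,\ x\cdot y=0\}\lesssim K^{2d-2}\ell(K).
\end{equation}
The case $x=0$ contributes $O(K^d)$. Otherwise $x$ is one of $O(K/|e|)$ multiples of a primitive vector $e$. The lattice $\Z^d\cap e^\perp$ has covolume $|e|$ and contains $d-1$ independent vectors of length at most $|e|$. So it has $O(K^{d-1}/|e|)$ points in $\mathbb B$. Summing $K^d/|e|^2$ over $|e|\lesssim K$ gives \eqref{orth}.

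Now let $x_1,x_2$ lie in the balls of radii $K\ge K'$ respectively, and let $\sum x_i=k$.

If $\zeta_1=\zeta_3$, then $z=x_1-x_3$ lies in a ball of radius $3K$, and either $3|z|^2+|3x_2-k|^2$ or $|z|^2-|x_2+k|^2$ is prescribed. By \eqref{orth} applied to $(z-z',z+z')$, a ball of radius $O(K)$ contains $O(K^{2d-2}\ell(K))$ pairs with $|z|=|z'|$. The same holds with $K'$, and Cauchy--Schwarz over the value of $|z|^2$ gives the bound.

If $\zeta_1=-\zeta_3$, then $y=x_1+x_3=k-x_2$ is nonzero and lies in a ball of radius $K'$. For fixed $y$, the point $x_1$ lies on a hyperplane normal to $y$. Inside the ball of radius $K$ this hyperplane meets $O((K/K')^{d-1})$ cubes of a grid of side $K'$. Each cube contains at most $\#\{|x|\lesssim K':x\cdot y=0\}$ solutions. Sum over $y$ using \eqref{orth}.
\end{proof}

\subsection{The diagram estimate}
\begin{prop}\label{diagram}
Let $T$ be a diagram with $1\le j\le p-1$ steps and largest radius $K_*$. Then
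\[
\E_\xi\sup_b|T|\lesssim\ell(K_*)^A\,\mathcal W,\qquad\mathcal W:=\prod_{\text{Gaussian steps}}K^\alpha\prod_{\text{end steps}}M^{-\nu}.
\]
In particular the scalar $1$ satisfies $\|1\|\lesssim1$.
\end{prop}
\begin{proof}
Note that $\mathcal W\ge1$. The last assertion follows from the first by unfolding \eqref{bignorm}.

Let $j=1$. The terms of $\xi_k$ with $|\mu|\sim2^i$ have total variance $O(i^{-4})$, so their sum has supremum $O(i^{1/2-2})$ in mean square. Hence $\E\|\xi_k\|_{L^\infty}^2\lesssim1$ and $\E_\xi|P_K\xi|\lesssim K^\alpha$.

From now on $j$ is even, and we fix one of the choices in \eqref{opnorm}. Let $k_{\rm in}$ and $\zeta$ be the frequency and sign of the input. All frequencies of $T$, as well as $k_0-\zeta k_{\rm in}$, are $O(K_*)$. So the weight in \eqref{opnorm} is $O(\ell(K_*)^2)$, and it remains to bound $\|L[T]\|_{X\to X}$.

\emph{Step 1: removing time.} Expand $\eta_\tau$, the input $w$ and the functions $b$ in their absolutely convergent Fourier series. By \eqref{duhamel} it suffices to take $w$ and the $b$'s to be time-independent unit vectors, and to bound, uniformly in these and in $\mu$,
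\[
\Big(\sum_{\lambda\in\Z}\varpi(\lambda+\mu)\|\mathsf A_\lambda(w,b)\|_{\ell^2}^2\Big)^{1/2}.
\]
Here $\mathsf A_\lambda$ is a matrix with row index $k_0$, whose column indices are the frequencies of $w$ and of the $b$'s. Its entries are sums of $c\,\widehat\Xi(\lambda-\Omega)$ under the constraints of the diagram, where $\Xi$ is the product of the factors $\xi_{k_i}^{\zeta_i}(t)$.

There are $O(K_*^{dp})$ choices for the frequencies of $T$. By H\"older's inequality each contributes at most $C\|\varpi\|_{\ell^3}^{1/2}\|\widehat\Xi\|_{\ell^3}$, and this remains true if $\varpi$ or the time frequencies of the $\xi$'s are restricted. The variance of $\widehat\Xi$ is a convolution of copies of $\omega^{-2}\in\ell^1$, and $\E\|\widehat\Xi\|_{\ell^3}$ is controlled by the square root of its $\ell^{3/2}$ norm. With $\Lambda=K_*^{6dp}$ we have
\[
\|\omega^{-2}\mathbf 1_{|\cdot|>\Lambda}\|_{\ell^{3/2}}+\|\varpi\mathbf 1_{|\cdot|>\Lambda}\|_{\ell^3}\lesssim\Lambda^{-1/3}.
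\]
So, up to an error of expectation $O(1)$, we may restrict $\lambda+\mu$ and the time frequencies of the $\xi$'s to $[-\Lambda,\Lambda]$. What remains is at most $C\ell(K_*)^{5/2}\sup_\lambda\|\mathsf A_\lambda\|_{\rm op}$.

\emph{Step 2: reduction to finitely many matrices.} By almost orthogonality we may restrict to $k_{\rm in}=z+x$ and $k_0=\zeta z+x'$ with $|x|,|x'|\lesssim K_*$, and take the supremum over $z\in\Z^d$. Except for $O(K_*^d)$ values of $z$, the coefficient $c$ does not depend on $z$. Moreover
\[
\Omega-\lambda=\phi(x'-x)+\Omega',\qquad\phi(y)=(1-\zeta)|z|^2-\lambda+2\zeta z\cdot y,
\]
where $\Omega'=O(K_*^2)$ does not depend on $(z,\lambda)$. Thus $\phi$ matters only through its restriction to the set $\{|y|\lesssim K_*:|\phi(y)|\le C\Lambda\}$. This set and the restriction are determined by a maximal affinely independent subset, which has at most $d+1$ points, and the values there. Hence only $O(K_*^C)$ different random matrices occur.

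Apply Lemma \ref{gauss}(3) to each of them with $\theta=\ell(K_*)$, and sum the $\theta$-th moments. Let $h^\Gamma$ be the array in $(k_0,\dots,k_q)$ equal to $c$ when $\Omega=\Gamma$ and all momentum constraints hold, and zero otherwise. Each flattening is a block matrix indexed by the time frequencies $\mu_i$. Its blocks are submatrices of flattenings of the $h^\Gamma$, multiplied by $\prod\omega(\mu_i)^{-1}$. Since $\sum\omega^{-2}<\infty$,
\[
\E\sup_\lambda\|\mathsf A_\lambda\|_{\rm op}\lesssim\ell(K_*)^{(p-1)/2}\sup\|h^\Gamma\|_{\rm op}.
\]
The supremum is over $\Gamma$ and over divisions of the indices into a row side containing $k_0$, and a column side containing the input and all ends. As $2+\frac52+\frac{p-1}2+1\le A$, it suffices to prove
\begin{equation}\label{flat}
\|h^\Gamma\|_{\rm op}\lesssim\ell(K_*)\mathcal W.
\end{equation}

\emph{Step 3: counting on one side.} Fix the indices on one side. We count the points of the support of $h^\Gamma$ on the other side. Call both the blocks and the outer chain \emph{chains}. In a chain, number the Gaussian momenta $x_1,\dots,x_l$ from the last step to the first, so that $|x_i+\dots+x_l|\le K_i$.

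Let $i_1<\dots<i_t$ be the positions in this chain that lie on the side being counted. The partial sums $z_s=x_{i_s}+\dots+x_{i_t}$ lie in fixed balls of radii $K_{i_s}$; we call them \emph{vertices}. The momenta of the chain on this side, including the output, input or end if present, are the consecutive differences of a sequence $z_0,z_1,\dots,z_t,0$ with $z_0$ fixed. There are two special cases.
\begin{itemize}
\item On the row side a block has no end. So $z_0$ is absent and $z_1$ is fixed. We call $z_1$ \emph{pinned}.
\item A block with one Gaussian step, lying entirely on the column side, is a pairing. We call this block and its vertex \emph{pure}. It contributes nothing to $\Omega$.
\end{itemize}
All other vertices are \emph{free}. Let $G$ be the maximum of $1$, the radii of the free vertices on this side, and the products of the radii of two consecutive ones in a chain. We claim that the count is
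\begin{equation}\label{side}
\lesssim\ell(K_*)\,G^{-1}\prod_{\rm free}K^d\prod_{\rm pure}K^{d/2}.
\end{equation}

Suppose first that all free vertices have been chosen. By \eqref{simple}, the frequency of a pure block is zero, or equals a frequency outside the pure blocks, or is shared with another pure block. The first two alternatives leave $O(1)$ choices. A group of at least two pure blocks with a common frequency has $O(\min K^d)\lesssim\prod K^{d/2}$ choices.

Next fix all free vertices except the one or two that realize $G$. We must show that these cost $\ell(K_*)G^{d-1}$. Two or three momenta vary, with prescribed sum and prescribed contribution to $\Omega$. If they contain no pairing, Lemma \ref{count} applies. If they contain a pairing, its frequency $k$ determines them all and lies in a ball of radius $O(G)$. By \eqref{simple}, either $k$ has $O(1)$ possible values or it is the frequency of a pure block, of radius $K$ say. In the latter case it has $O(\min(K,G)^d)\lesssim K^{d/2}G^{d-1}$ values, and the factor $K^{d/2}$ of that block was not used in the previous paragraph. This proves \eqref{side}.

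\emph{Step 4: putting together.} If $p=3$ and there is a pure block, it is the whole diagram. Then \eqref{simple} shows that both counts are $O(1)$, and \eqref{flat} follows. Exclude this case, and let $\bar G$ be the product of the two numbers $G$. By Schur's test,
\[
\|h^\Gamma\|_{\rm op}^2\lesssim\ell(K_*)^2\,\bar G^{-1}\prod_{\rm free}K^d\prod_{\rm pure}K^{d/2}.
\]
We compare this with $\mathcal W^2=\prod K^{d-2\nu}\prod M^{-2\nu}$. For a pinned vertex and the end of its block, $1\le K^{d-2\nu}M^{-2\nu}$, because $M\le K$ and $4\nu\le d$. For a pure block, $K^{d/2}\le K^{d-2\nu}M^{-2\nu}$, because now $4\nu\le1\le d/2$. It remains to show that
\begin{equation}\label{gain}
\prod_{\rm free}K\prod_{\substack{\text{blocks with all}\\\text{vertices free}}}M\le\bar G^{(p-1)/2}.
\end{equation}
The outer chain, and any block with a pinned vertex, has an even number $l'$ of free vertices. On either side these are covered by at most $l'/2$ consecutive pairs or single vertices. So their radii have product at most $\bar G^{l'/2}$. A block with all vertices free lies on the column side and has an odd number $l\ge3$ of them. Then $MK_1\le K_1K_2\le\bar G$ and $K_2\cdots K_l\le\bar G^{(l-1)/2}$. In each case the exponent is at most half the number of steps in the chain. This proves \eqref{gain}, and hence \eqref{flat}.
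\end{proof}

\section{The tree ansatz}\label{ansatz}

\subsection{First reductions}
We follow \cite[Section 5.1]{DNY2}. Let $\mf(u)=\sum|u_k|^2$. For $q=2h+1$ put
\[
\Nc_q(u)=W^{h+1,h}(u;\mf(u))-(h+1)\,u\fint W^{h,h}(u;\mf(u)).
\]
Expanding $\mf(u)$ in Fourier coefficients shows that $\Nc_q$ is the $q$-linear expression with coefficient $c_q$, and that $\fint W^{h,h}(u;\mf(u))$ has coefficient $c(k_2,\dots,k_q)$. Also $\Nc_1=0$. By \eqref{wick},
\[
W^{a,b}(z;\sigma)=\sum_ii!\binom ai\binom bi(\mf-\sigma)^iW^{a-i,b-i}(z;\mf).
\]
The quantity $\mf_N^*=\mf(u_N)-\sigma_N$ is conserved. It converges almost surely as $N\to\infty$, since $\sum\rho_k^4<\infty$. Set
\begin{equation}\label{phase}
B_N(t)=\frac{p+1}2\int_0^t\fint W_N^{p-1}(u_N)\,dt',\qquad\widetilde u_N=e^{iB_N}u_N,\qquad v_N=e^{-it\Delta}\widetilde u_N.
\end{equation}
The preceding identities give $(i\partial_t+\Delta)\widetilde u_N=\sum_q\Upsilon_{q,N}\Pi_N\Nc_q(\widetilde u_N)$. Here $q$ is odd, $3\le q\le p$, and $\Upsilon_{q,N}$ is a constant multiple of $(\mf_N^*)^{(p-q)/2}$. So on $[-\tau,\tau]$,
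\begin{equation}\label{fixed}
v_N=\Pi_Nf+\sum_q\Upsilon_{q,N}\Pi_N\Mc_{c_q}(v_N,\dots,v_N).
\end{equation}

\subsection{Construction of the trees}
A \emph{tree} $\af$ is either a leaf, or a root with an ordered list of $q$ trees $\af_1,\dots,\af_q$ as children, where $3\le q\le p$ is odd. Every leaf and node carries a dyadic label. Let $|\af|$ be the number of leaves. If the root has label $N$, put
\[
v_\af=\Delta_Nf\quad\text{(leaf)},\qquad v_\af=\Delta_N\Mc_{c_q}(v_{\af_1},\dots,v_{\af_q})\quad\text{(otherwise)}.
\]
For a tuple $\ab=(\af_1,\dots,\af_j)$ let $|\ab|=\sum|\af_i|$ and $T_\ab=\bigotimes v_{\af_i}$. Let $\ab^i$ be the tuple with $\af_i$ omitted. In sums, tuples have length $0\le j\le p-1$, and the empty tuple gives $T_\ab=1$.

Let $\ab$ be the list of children of $\af$, with root labels $N_i$. Define recursively
\begin{equation}\label{defJ}
J_\af=\ell(N)^{-2}\quad\text{(leaf)},\qquad J_\af=\sum_i\jb{\log(N/N_i)}^{-2}\,|T_{\ab^i}|\,J_{\af_i}\quad\text{(otherwise)}.
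\end{equation}
Let $D_M$ be the derivative with respect to the Gaussians in shell $M$. By the product rule and \eqref{opnorm},
\begin{equation}\label{jac}
\|D_Mv_\af\|_{\ell^2\to X}\le C\gamma_MJ_\af,
\end{equation}
with $C$ independent of $\af$. Likewise, for each child,
\begin{equation}\label{size}
\|v_\af\|_X\le\jb{\log(N/N_i)}^{-2}\,|T_{\ab^i}|\,\|v_{\af_i}\|_X.
\end{equation}

\subsection{The a priori estimates}
For large dyadic $n$ let $\Ac_n$ be the set of trees with at most $n$ leaves. Put
\[
R_n=2^{\lceil\sqrt n\rceil},\qquad r_n=\exp\Big(\sum_{n'\ge n,\ n'\text{ dyadic}}(n')^{-1/3}\Big)\in[1,2].
\]
Summing over tuples of trees in $\Ac_n$, define
\[
\mathsf F_n=\sum_{j\ge2}\sum_{\ab\in\Ac_n^j}r_n^{|\ab|}|\E_{R_n}T_\ab|,\qquad\mathsf Y_n=\sum_{j\ge0}\sum_{\ab\in\Ac_n^j}r_n^{|\ab|}\|\E_{R_n}T_\ab\|.
\]

\begin{prop}\label{apriori}
There is a constant $\delta>0$ with the following properties, for all large dyadic $n$. Let $\mathtt{Good}(n)$ be the event
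\[
\mathsf F_n\le\delta,\qquad\mathsf Y_n\le n^{1/4},\qquad\mf(\Pi_{R_n}f)\le R_n^2.
\]
\begin{enumerate}
\item For fixed $n$, $\lim_{\tau\to0}\E\mathsf F_n=0$ and $\limsup_{\tau\to0}\E\mathsf Y_n\le C$, with $C$ independent of $n$.
\item For every $\tau$, outside a subset of $\mathtt{Good}(n)$ of probability $O(n^{-1/4})$, we have on $\mathtt{Good}(n)$
\[\mathsf F_{2n}\le\mathsf F_n+2n^{-1/2},\qquad\mathsf Y_{2n}\le\mathsf Y_n+2n^{-1/2}.\]
\end{enumerate}
\end{prop}

\section{Comparison estimates}\label{compare}

Fix a dyadic $m$ and $R\in\{1/2,1,2,4,\dots\}$. A leaf is \emph{frozen} if its label is at most $R$. For a random variable $V\ge0$ attached to a tree or tuple $\ab$ with $1\le|\ab|\le m$, put
\[
[V]=\big(\E_RV^{m/|\ab|}\big)^{|\ab|/m}.
\]
For the empty tuple put $[\|1\|]=\|1\|$. By H\"older's inequality, $[\,\cdot\,]$ is submultiplicative when tuples are concatenated.

\begin{prop}\label{comp}
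Let $\varepsilon=Cm^{(d+1)/2}\ell(R)^{-d-3}$, with $C$ large. For a tuple of length $1\le j\le p-1$ with $|\ab|\le m$,
\begin{align}
\big[\|T_\ab-\E_RT_\ab\|\big]&\le\varepsilon\sum_i[J_{\af_i}]\big[\|T_{\ab^i}\|\big],\label{fluct}\\
\|\E_RT_\ab\|&\le C\beta(mR)^{-1}\big[\|v_{\af_i}\|_X\big]\big[\|T_{\ab^i}\|\big]\qquad\text{for each }i,\text{ if }R\ge1.\label{frozen}
\end{align}
If $\ab$ has no frozen leaf, then
\begin{equation}\label{unfrozen}
\big[\|T_\ab\|\big]\le C\varepsilon^j\prod_i[J_{\af_i}].
\end{equation}
\end{prop}
\begin{proof}
Call an $X$-valued polynomial $a$ in finitely many $g_k,\bar g_k$ a \emph{field} if each monomial $\prod g_{k_l}^{\zeta_l}$ in $a_k$ has $\sum\zeta_lk_l=k$ and $\sum\zeta_l=1$. Each $v_\af$ is a field of degree $|\af|$. Averaging over some shells preserves fields, since it only deletes monomials or factors $|g_k|^2$. It also preserves \eqref{jac}, with $J$ replaced by its average.

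Let $T=\bigotimes a_i$ be a product of fields of total degree at most $m$, with $\|D_Ma_i\|\lesssim\gamma_MJ_i$. Let $T_i$ be the product with $a_i$ omitted. Inspecting the monomials gives
\begin{equation}\label{momentum}
\E_MT=\E_MP_{mM}T,\qquad\E T=\E P_*T.
\end{equation}
In particular $\E T=0$ if there is an odd number of factors. Below, $\Ns$ is any permutation-invariant seminorm that is an increasing limit of continuous ones.

\emph{Step 1: the Gaussian step.} Let $\E^{(M)}$ be the average over shell $M$. By \eqref{momentum},
\[
T-\E_RT=\sum_{M>R}\E_M\big(P_{mM}T-\E^{(M)}P_{mM}T\big).
\]
Remove $\E_M$ by Jensen's inequality, and apply Lemma \ref{gauss}(1) in the variables of shell $M$. This produces the tensors $P_{mM}(D_Ma_i\,g'\otimes T_i)$. For fixed $g$, apply Lemma \ref{gauss}(2) in $g'$. For $1\le\theta\le m$, with norms conditional on the shells up to $R$, we obtain
\begin{equation}\label{Gstep}
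\|\Ns(T-\E_RT)\|_{L^\theta}\lesssim\sqrt m\sum_{M>R}\gamma_M\sum_i\big\|J_i\,\E_\xi\Ns(P_{mM}(\xi\otimes T_i))\big\|_{L^\theta}.
\end{equation}
For $\Ns=\|\cdot\|$, the inner expectation is at most $\beta(mM)^{-1}\|T_i\|$ by \eqref{bignorm}. Since $\kappa=A+d+8$ and $\alpha<d/2$,
\begin{equation}\label{weights}
\sqrt m\sum_{M>R}\gamma_M\beta(mM)^{-1}\lesssim m^{\alpha+1/2}\ell(m)^{A+2}\sum_{M>R}\ell(M)^{-d-4}\lesssim m^{(d+1)/2}\ell(R)^{-d-3}.
\end{equation}
This proves \eqref{fluct}. Lemma \ref{gauss}(2) and \eqref{bignorm} also give the deterministic inequality
\begin{equation}\label{determ}
\|P_K(a\otimes T')\|\lesssim\beta(K)^{-1}\|a\|_X\|T'\|.
\end{equation}
Together with \eqref{momentum} this proves \eqref{frozen}.

\emph{Step 2: the end step.} Suppose the $a_i$ depend only on shells above $R$. Let $a_i^M$ be the average of $a_i$ over the shells up to $M$. Then $a_i^R=a_i$, and $a_i^M=0$ for large $M$. Put $b_i^M=a_i^{M/2}-a_i^M$. Telescoping and \eqref{momentum} give
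\[
\E T=\sum_{M>R}\sum_i\E P_*\Big(\bigotimes_{i'<i}a_{i'}^M\otimes b_i^M\otimes\bigotimes_{i'>i}a_{i'}^{M/2}\Big).
\]
Let $T_i^M$ be the product of the factors other than $b_i^M$. They are fields that depend only on shells $\ge M$. By Lemma \ref{gauss}(1), for $\theta\le m$ the $L^\theta$ norm of $\|b_i^M\|_X$ is at most $C\sqrt m\,M^{d/2}\gamma_M\|J_i\|_{L^\theta}$. Hence, if $1/\theta+1/\theta'\le1$,
\begin{equation}\label{Estep}
\Ns(\E T)\lesssim\sqrt m\sum_{M>R}M^{d/2}\gamma_M\sum_i\|J_i\|_{L^\theta}\Big\|\sup_{\|b\|_X\le1}\Ns(P_*(b\otimes T_i^M))\Big\|_{L^{\theta'}}.
\end{equation}

\emph{Step 3: iteration.} Suppose $\ab$ has no frozen leaf, and write $T_\ab=(T_\ab-\E T_\ab)+\E T_\ab$. Apply \eqref{Gstep} and \eqref{Estep} with $\Ns=\|\cdot\|$, using the exponent $m/|\af_i|$ for $J_i$. Each resulting term is a seminorm of a product of one fewer fields, so we may repeat until no field remains.

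After an end step with parameter $M$, an odd number of fields remains, and they depend only on shells $\ge M$. So the next step is Gaussian, and all subsequent radii are at least $M$. Unfold \eqref{bignorm} and move the suprema inside the expectations. We obtain $\prod[J_{\af_i}]$ times a weighted sum of quantities $\E_\xi\sup_b|T|$, where each $T$ is a diagram, constructed from its last step to its first.

Apply Proposition \ref{diagram}, bounding $\ell(K_*)^A$ by $\prod\ell(K)^A$. A step coming from \eqref{bignorm} contributes $\sum_K\ell(K)^{-2}\lesssim1$. A step coming from \eqref{Gstep} contributes at most the left side of \eqref{weights}. A step coming from \eqref{Estep} contributes $\sqrt m\sum_{M>R}M^\alpha\gamma_M$, which is smaller. This proves \eqref{unfrozen}.
\end{proof}

\section{Proof of Proposition \ref{apriori}}\label{proofprop}

\subsection{The initial stage}
Take $R=1/2$ and $m\ge pn$, so that no leaf is frozen. By \eqref{defJ} and \eqref{unfrozen},
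\[
\sup_\tau[J_\af]\le C_n\sum_i\jb{\log(N/N_i)}^{-2}\prod_{i'}\sup_\tau[J_{\af_{i'}}]
\]
for each $\af\in\Ac_n$ that is not a leaf. By induction on the number of leaves, $\sum_{\Ac_n}\sup_\tau[J_\af]<\infty$. By \eqref{unfrozen} again, $\sup_\tau\E\|T_\ab\|$ is summable over tuples from $\Ac_n$. We may therefore let $\tau\to0$ term by term.

By \eqref{short}, $\E|T_\ab|\to0$ when $j\ge2$. If $\af$ is not a leaf, \eqref{short} and \eqref{size} show that all moments of $\|v_\af\|_X$ tend to zero. Repeated use of \eqref{determ} gives $\|T_\ab\|\le C_\ab\prod\|v_{\af_i}\|_X$. So $\E\|T_\ab\|\to0$ unless $\ab$ consists of leaves. The tuples of leaves contribute $O(1)$, by \eqref{unfrozen} with $m$ depending only on $p$. Jensen's inequality now proves part (1).

\subsection{Closing the estimates}
For the rest of this section $n$ is large, $R=R_n$, and $m$ is the least dyadic number $\ge2pn$. Then
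\[
\varepsilon\lesssim n^{-1},\qquad C\beta(mR)^{-1}\le R^d,\qquad R\le2^{\sqrt n+1}.
\]
Fix values of the Gaussians in the shells up to $R$ for which $\mathtt{Good}(n)$ holds.

Let $\Bc\subset\Ac_{2n}$ be closed under taking subtrees, and let $1\le r\le4$. Put $\mathbf J(\Bc)=\sum_\Bc r^{|\af|}[J_\af]$. Summing over tuples from $\Bc$, put
\begin{gather*}
\mathbf F(\Bc)=\sum_{j\ge2}r^{|\ab|}\big[|T_\ab|\big],\qquad\widehat{\mathbf F}(\Bc)=\sum_{j\ge2}r^{|\ab|}|\E_RT_\ab|,\\
\widehat{\mathbf Y}(\Bc)=\sum r^{|\ab|}\|\E_RT_\ab\|,\qquad\mathbf E(\Bc)=\sum r^{|\ab|}\big[\|T_\ab-\E_RT_\ab\|\big].
\end{gather*}
Fix $C_0\ge4\sum_N\ell(N)^{-2}+p\sum_{i\in\Z}\jb{i\log2}^{-2}$, and set $\delta=1/(8C_0)$.

\begin{lem}\label{close}
Suppose that every $\Bc'\subset\Bc$ that is closed under subtrees and has $\mathbf J(\Bc')\le2C_0$ satisfies $\widehat{\mathbf F}(\Bc')\le2\delta$ and $\widehat{\mathbf Y}(\Bc')\le2n^{1/4}$. Then
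\[
\mathbf J(\Bc)\le2C_0,\qquad\mathbf F(\Bc)\le3\delta,\qquad\mathbf E(\Bc)\lesssim n^{-3/4}.
\]
\end{lem}
\begin{proof}
Let $\Bc_l$ be the set of trees in $\Bc$ with at most $l$ leaves. Assume $\mathbf J(\Bc_l)\le2C_0$, which is trivial for $l=0$. Let $\mathbf Y_j$ be the sum of $r^{|\ab|}[\|T_\ab\|]$ over $\Bc_l^j$, and let $\widehat{\mathbf Y}_j$ be the corresponding part of $\widehat{\mathbf Y}(\Bc_l)$. By \eqref{fluct},
\[
\mathbf Y_j\le\widehat{\mathbf Y}_j+2pC_0\varepsilon\,\mathbf Y_{j-1},\qquad\mathbf Y_0=\widehat{\mathbf Y}_0.
\]
Hence $\sum\mathbf Y_j\le4n^{1/4}$ and $\mathbf E(\Bc_l)\lesssim\varepsilon n^{1/4}\lesssim n^{-3/4}$. It follows that $\mathbf F(\Bc_l)\le\widehat{\mathbf F}(\Bc_l)+\mathbf E(\Bc_l)\le3\delta$. Summing \eqref{defJ} gives
\[
\mathbf J(\Bc_{l+1})\le C_0+C_0\mathbf F(\Bc_l)\mathbf J(\Bc_l)\le2C_0,
\]
which completes the induction.
\end{proof}

\subsection{Doubling the degree}
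We prove part (2). Call trees in $\Ac_n$ \emph{small} and trees in $\Ac_{2n}\setminus\Ac_n$ \emph{large}. Let $\mathcal H$ be the set of trees in $\Ac_{2n}$ with no frozen leaf. Put $S_\af=0$ for $\af\in\mathcal H$, and $S_\af=\|v_\af\|_X$ otherwise. Put $U_\af=[J_\af]+[S_\af]$.

For every tuple from $\Ac_{2n}$ we have the crude bound
\begin{equation}\label{crude}
\big[\|T_\ab\|\big]\le R^C\prod_iU_{\af_i}.
\end{equation}
If there is no frozen leaf, this is \eqref{unfrozen}. Otherwise it follows by induction on $j$ from \eqref{fluct} and from \eqref{frozen}, applied to a tree with a frozen leaf.

\emph{Step 1: small trees, and trees with no frozen leaf.} By $\mathtt{Good}(n)$, Lemma \ref{close} applies to $\Ac_n$ with $r=r_n$. If $\af$ has a frozen leaf, following \eqref{size} down to that leaf gives $S_\af\le\ell(R)^2RJ_\af$. Therefore
\begin{equation}\label{small}
\mathbf F(\Ac_n)\le3\delta\quad\text{at radius }r_n,\qquad\sum_{\Ac_n}r_n^{|\af|}U_\af\le R^2.
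\end{equation}
Lemma \ref{close} also applies to $\mathcal H$ with $r=4$. Indeed, if $\Bc'\subset\mathcal H$ and $\mathbf J(\Bc')\le2C_0$, then \eqref{unfrozen} gives $\widehat{\mathbf F}(\Bc')\lesssim\varepsilon$ and $\widehat{\mathbf Y}(\Bc')\lesssim1$. Since $r_n\le2$,
\begin{equation}\label{largeH}
\sum_{\af\in\mathcal H\text{ large}}r_n^{|\af|}U_\af\le2C_0\,2^{-n}.
\end{equation}

\emph{Step 2: trees with a frozen leaf.} We claim that
\begin{equation}\label{largeS}
\sum_{\Ac_{2n}}r_n^{|\af|}[S_\af]\le2R^2.
\end{equation}
The frozen leaves themselves contribute at most $R^2$. Any other $\af\in\Ac_{2n}\setminus\mathcal H$ has at most one large child. If there is a large child with a frozen leaf, select it. Otherwise select any child with a frozen leaf. Apply \eqref{size} to the selected child.

Its siblings are either all small, or all small except for one large tree in $\mathcal H$. By \eqref{small}, the sum of $r_n^{|\ab|}[|T_\ab|]$ over sibling tuples of the first kind is at most $3\delta$. By \eqref{crude}--\eqref{largeH}, the sum over those of the second kind is at most $R^C2^{-n}\le\delta$. So if $\mathbf S_l$ is the part of \eqref{largeS} with $|\af|\le l$, then
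\[
\mathbf S_{l+1}\le R^2+4C_0\delta\,\mathbf S_l=R^2+\tfrac12\mathbf S_l.
\]
This proves \eqref{largeS}.

\emph{Step 3: decreasing the radius.} We apply Lemma \ref{close} to $\Ac_{2n}$ with $r=r_{2n}$. For a large tree,
\[
r_{2n}^{|\af|}\le e^{-n^{2/3}}r_n^{|\af|}.
\]
Let $\Bc'\subset\Ac_{2n}$ be closed under subtrees, with $\mathbf J(\Bc')\le2C_0$. By \eqref{largeS}, $\sum_{\Bc'}r_{2n}^{|\af|}U_\af\le3R^2$. Consider a tuple from $\Bc'$ containing a large tree $\af_i$. If $\af_i\in\mathcal H$, use \eqref{crude}. If not, use \eqref{frozen} and then \eqref{crude}. This gives
\[
\|\E_RT_\ab\|\le R^CV_{\af_i}\prod_{i'\ne i}U_{\af_{i'}},
\]
where $V_\af=U_\af$ for $\af\in\mathcal H$ and $V_\af=[S_\af]$ otherwise. By \eqref{largeH} and \eqref{largeS}, these tuples contribute at most $R^Ce^{-n^{2/3}}\le n^{-1/2}$ in total. The tuples of small trees are controlled by $\mathsf F_n$ and $\mathsf Y_n$. Hence
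\begin{equation}\label{hats}
\widehat{\mathbf F}(\Bc')\le\mathsf F_n+n^{-1/2},\qquad\widehat{\mathbf Y}(\Bc')\le\mathsf Y_n+n^{-1/2}.
\end{equation}
So Lemma \ref{close} applies. It shows that \eqref{hats} holds for $\Bc'=\Ac_{2n}$, and that $\mathbf E(\Ac_{2n})\lesssim n^{-3/4}$.

\emph{Step 4: freezing more modes.} Let $\mathcal E=\sum r_{2n}^{|\ab|}\|T_\ab-\E_RT_\ab\|$, summed over tuples from $\Ac_{2n}$. Since $R_{2n}\ge R$, Jensen's inequality and \eqref{hats} give
\[
\mathsf F_{2n}\le\mathsf F_n+n^{-1/2}+\E_{R_{2n}}\mathcal E,\qquad\mathsf Y_{2n}\le\mathsf Y_n+n^{-1/2}+\E_{R_{2n}}\mathcal E.
\]
Moreover $\E_R\mathcal E\lesssim n^{-3/4}$. By Markov's inequality, $\E_{R_{2n}}\mathcal E>n^{-1/2}$ has conditional probability $O(n^{-1/4})$. This proves part (2).\qed

\section{Proof of the main result}\label{proofmain}

\subsection{Absolute convergence}
Fix a large dyadic $n_0$. By Proposition \ref{apriori}(1), for all small $\tau$ we have $\mathsf F_{n_0}\le\delta/2$ and $\mathsf Y_{n_0}\le n_0^{1/4}/2$ outside an event of probability $O(n_0^{-1/4})$. Since $\E\,\mf(\Pi_Rf)\lesssim R^{2\nu}\le R$, the last condition in $\mathtt{Good}(n)$ fails with probability $O(R_n^{-1})$.

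The increments and the exceptional probabilities in Proposition \ref{apriori}(2) are summable over dyadic $n$. Hence, with probability $1-O(n_0^{-1/4})$, the event $\mathtt{Good}(n)$ holds for all $n\ge n_0$ and $\mathsf Y_n\le n_0^{1/4}$. For each fixed tuple, $\E_{R_n}T_\ab=T_\ab$ once $n$ is large. Fatou's lemma then gives $\sum_\ab\|T_\ab\|<\infty$.

Let $n_0\to\infty$, and apply the same argument to $\Theta f$ for every integer $\Theta\ge1$. We conclude that almost surely, for every $\Theta$ there is $\tau>0$ with
\begin{equation}\label{absolute}
\sum_\af\Theta^{|\af|}\|v_\af\|_Z+\sum_\ab\Theta^{|\ab|}|T_\ab|<\infty.
\end{equation}

\subsection{Proof of Theorem \ref{main}}
Almost surely $\Upsilon_{q,N}$ converges to a limit $\Upsilon_q$. Choose $\Theta\ge\sup_{q,N}|\Upsilon_{q,N}|$, and take $\tau$ as in \eqref{absolute}. Let $\Upsilon_{\af,N}$ be the product of the $\Upsilon_{q,N}$ over the internal nodes of $\af$, where $q$ is the number of children. Define $\Upsilon_\af$ similarly. Both are bounded by $\Theta^{|\af|}$.

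The sum of $\Upsilon_{\af,N}v_\af$ over trees with all labels at most $N$ involves finitely many frequencies, and converges absolutely and uniformly in time. Grouping the trees by their children shows that it solves \eqref{fixed} on $[-\tau,\tau]$. By uniqueness for this ordinary differential equation, it equals $v_N$ there. By dominated convergence, $v_N$ converges in $C_t^0H_x^{s_{pr}}$ to
\begin{equation}\label{series}
v=\sum_\af\Upsilon_\af v_\af.
\end{equation}

Let $e\in X$ be the constant function $1$, which is supported at $k=0$. By Section \ref{ansatz}, $B_N(t)$ is a linear combination of $t$ and the functions $i\Mc_{c_q'}(e,v_N,\dots,v_N)_0$, with coefficients that are polynomials in $\mf_N^*$. Expand each $v_N$. A tuple $\ab$ contributes $O(\Theta^{|\ab|}|T_\ab|)$ in $L^\infty$, so $B_N$ converges uniformly to some $B$ by \eqref{absolute}. With \eqref{phase}, this proves parts (1) and (2).

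Finally, $\Pi_Nv$ is the part of \eqref{series} with root label at most $N$. So $\Mc_{c_q}(\Pi_Nv,\dots,\Pi_Nv)$ is a sum over the trees with $q$ children whose root labels are at most $N$. By \eqref{absolute} it converges in $C_t^0H_x^{s_{pr}}$, and $v-f$ is the sum of these limits weighted by $\Upsilon_q$. Applying $(i\partial_t+\Delta)e^{it\Delta}$ gives
\begin{equation}\label{limiteq}
(i\partial_t+\Delta)\widetilde u=\sum_q\Upsilon_q\lim_{N\to\infty}\Nc_q(\Pi_N\widetilde u)
\end{equation}
in distributions. This is part (3).\qed

\subsection{Proof of Remark \ref{subcrit}}
Let $w_M=M^{s_{pr}-s}\ell(M)^\kappa$, a bounded sequence. Then $f'=\sum w_M^{-1}\Delta_Mf$ satisfies \eqref{data}. Let $v_\af'$ be its iterates. We have $v_\af=v_\af'\prod w_M$, the product being over the labels of the leaves. If $M_*$ is the largest of these labels, all frequencies of $v_\af$ are at most $|\af|M_*$. So for $s_{pr}\le s'<s$,
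\[
\|v_\af\|_{C_t^0H_x^{s'}}\le C_{s'}\big(2+2\sup_Mw_M\big)^{|\af|}\|v_\af'\|_Z.
\]
Now use \eqref{absolute} for $f'$, with a sufficiently large $\Theta$ independent of $s'$.\qed

\section{Final remarks}

\subsection{The exact endpoint}
The size of $\kappa$ is dictated by \eqref{weights}. The factor $m^\alpha$ there comes from the momentum bound \eqref{momentum}, and the logarithms come from Proposition \ref{diagram}. Reaching $\kappa=0$ would require removing all these losses, and also dealing with the action on the low modes described in Section \ref{scaling}. In particular, Theorem \ref{main} does not settle the Gibbs measure problem for $d=p=3$ posed in \cite{DNY2}.

\textbf{Open problem 1.} Assume equality in \eqref{data}. Does $u_N$ converge in $C_t^0H_x^{s_{pr}-}$ exactly when $\kappa>1/(2(p-1))$, as Section \ref{scaling} suggests?

\subsection{One dimension}
The hypothesis $d\ge2$ is used mainly in Lemma \ref{count} and for the pure blocks in Proposition \ref{diagram}. When $d=1$ the three-vector count loses a divisor function, and over-pairings need a finer treatment.

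\textbf{Open problem 2.} Prove Theorem \ref{main}, with some value of $\kappa$, for $d=1$ and $p\ge5$.

\end{document}
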